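\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\B}{\mathscr B}
\newcommand{\N}{\mathscr N}
\newcommand{\Ric}{{\mathscr Ric}}
\newcommand{\dv}{{\rm div}_f}

\begin{document}

\title[The critical $p$-Laplace equation]
{The critical $p$-Laplace equation on smooth metric measure spaces: A Hamilton-Souplet-Zhang estimate and rigidity without conditions at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local gradient estimate of Hamilton-Souplet-Zhang type for positive solutions of weighted $p$-Laplace equations whose nonlinearity may have critical Sobolev growth. The only geometric hypothesis is non-negativity of the Bakry-\'Emery $m$-Ricci tensor. As a consequence, a complete $n$-manifold of non-negative Ricci curvature on which $-\Delta_p u=u^{p^*-1}$ has a positive solution is Euclidean space, and the solution is an Aubin-Talenti function. This holds for every $n\ge2$ and $1<p<n$, with no assumption on the energy or growth of the solution. We also obtain Harnack and energy inequalities of Schoen type with constants depending only on $m$ and $p$.
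\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{sec1}

The purpose of this paper is to determine which complete spaces of non-negative Ricci curvature carry a positive solution of the critical $p$-Laplace equation. The equation governs the extremals of the Sobolev inequality and, for $p=2$, the bubbles of the Yamabe problem. One expects Euclidean space to be the only such space. We prove this in the setting of smooth metric measure spaces and for a general class of nonlinearities.

Let $(M,g)$ be a complete connected Riemannian manifold without boundary, of dimension $n\ge2$. Let $f$ be a smooth potential and $d\mu=e^{-f}dv_g$. We study positive solutions of
\begin{equation} \label{eq}
-\Delta_{p,f}u=-\dv(|\nabla u|^{p-2}\nabla u)=\N(u),
\end{equation}
where $\dv X={\rm div}X-\langle\nabla f,X\rangle$. The curvature of $(M,g,d\mu)$ is measured by
\[
\Ric_f=\Ric+\nabla\nabla f,\qquad \Ric_f^m=\Ric_f-\frac{\nabla f\otimes\nabla f}{m-n}.
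\]
Here $m\ge n$ is a real number, and $m=n$ means that $f$ is constant and $\Ric^m_f=\Ric$. Throughout, $1<p<m$, $p'=p/(p-1)$ and $p^*=mp/(m-p)$.

The nonlinearity $\N$ is positive and continuous on $(0,\infty)$ and integrable near zero. We assume that for some $\sigma>0$,
\begin{equation} \label{H}
\sigma F(t)\le t\N(t)\le p^*F(t),\qquad F(t)=\int_0^t\N(\tau)\,d\tau,\qquad t>0.
\end{equation}
The upper bound is Pohozaev's sign condition, and the lower bound holds with $\sigma=1$ whenever $\N$ is non-decreasing. The main example is the {\bf critical power} $\N(t)=t^{p^*-1}$. Finite positive combinations of powers $t^q$ with $-1<q\le p^*-1$ are also allowed.

On $\mathbb R^n$ the solutions for the critical power were classified by Caffarelli, Gidas and Spruck \cite{CGS} when $p=2$. For general $p$, solutions of finite energy were classified in \cite{Sc,Ve1} ({\it see} also \cite{CFR}), and the energy assumption was removed for restricted ranges of $p$ in \cite{CMR,Ou,Ve2}. Recent Euclidean work of Zhang, described in \cite[Section 1]{JS}, treats the $p$-Laplacian when $\N(t)/t^{p^*-1}$ is non-increasing and lies between two positive constants. Such nonlinearities satisfy \eqref{H}. For the Laplacian on $\mathbb R^n$, Li and Zhang \cite{LZ} and Jleli and Samet \cite{JS} cover nonlinearities that \eqref{H} does not, and our classification adds nothing in that case.

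On manifolds with $\Ric\ge0$, subcritical powers admit no positive solutions, by \cite{GS} for $p=2$ and by \cite{HSW}, following \cite{SeZ}, for general $p$. For the critical power the closest results known to us are these:
\begin{itemize}
\item For $p=2$, Catino and Monticelli \cite{CM} proved rigidity when $n=3$, and Ciraolo, Farina and Polvara \cite{CFP} when $n\le5$. In higher dimensions these papers and \cite{FMM} assume finite energy or impose conditions at infinity.
\item For general $p$, Sun and Wang \cite{SW}, following \cite{CMR,Ou,Ve2}, proved rigidity when $p$ exceeds a threshold of size about $n/3$. For smaller $p$ they need further hypotheses on the solution.
\end{itemize}
Theorem \ref{thm-rigid} removes all these restrictions.

We work in the weighted setting of Taheri and Vahidifar \cite{TV}, and our argument resembles their scheme for the fast diffusion equation, in the tradition of \cite{Ha,SZ}. One passes from $u$ to a pressure $v$, applies the weighted Bochner formula to a function of the form $|\nabla v|^s/v^q+\Gamma(v)$, and localises to bound the gradient in terms of $\sup v$. A Liouville theorem follows when the radius tends to infinity. We take
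\[
v=u^{-p/(m-p)},\qquad P=\frac m{p'}\frac{|\nabla v|^p}{v}+\Gamma(v).
\]
For $p=2$ this is the pressure of \cite{TV} at the end-point diffusion exponent $1-2/m$, with $s=2$ and $q=1$. At these values the quadratic term that absorbs the cut-off errors in \cite{TV} has coefficient zero. Thus $P$ is a subsolution, but a different way of localising is needed.

The new ingredient is Proposition \ref{prop-key}. The equation for $P$ degenerates where $u$ concentrates and where $\nabla u$ vanishes. Near an almost maximum of $P$, a single Lipschitz function $\rho$ detects both degeneracies, and the set $\{\rho\le t\}$ has measure $O(t^{m-1/2})$. This set is too small to contain a long path or to separate a ball, so the almost maximal value of $P$ spreads past it. The argument takes no limits of manifolds, and collapsing causes no difficulty.

Functions like $P$ go back to Payne and Philippin \cite{PP}. The divergence identity in Lemma \ref{lem-bochner} is a form of Obata's identity \cite{Ob}, as developed in \cite{SeZ,CFR,Ou,CFP}. The function $b$ below is analogous to the one Colding \cite{Co} associates with the Green's function. For the Euclidean Laplacian, \cite{JS} also combines a Lipschitz inverse power of $u$ with a maximum principle for $P$ across concentration points, within a compactness argument.

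\medskip\noindent
{\bf Plan of the paper.} Section \ref{sec2} states the results. Section \ref{sec3} derives the differential inequality and a maximum principle for $P$. Section \ref{sec4} carries out the localisation and proves the local estimates. Section \ref{sec5} treats entire solutions.

\medskip\noindent
{\bf Notation.} We write $\B_r(x)$ for the open geodesic ball, omitting the centre when it is clear, and $z_+=\max(z,0)$. Integrals are taken against $d\mu$, and $\fint$ denotes an average. A {\it solution} in an open set $\Omega$ is a positive continuous function $u\in W^{1,p}_{loc}(\Omega)$ satisfying \eqref{eq} weakly. By \cite{DiB,To} it is of class $\mathscr C^{1,\alpha}_{loc}$. On the open set $\mathscr R=\{\nabla u\ne0\}$ the equation is locally uniformly elliptic, so difference quotients give $u\in W^{2,2}_{loc}(\mathscr R)$.

\section{A Hamilton-Souplet-Zhang estimate in the range $1<p<m$} \label{sec2}

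We begin with the local estimate, on which the other results rest.

\begin{theorem} \label{thm-local}
Let $(M,g,d\mu)$ be a complete smooth metric measure space with $\Ric_f^m\ge0$. Let $1<p<m$ and assume \eqref{H}. There is $C=C(m,p,\sigma)$ such that every solution of \eqref{eq} in $\B_R(x_0)$ satisfies
\begin{equation} \label{est}
\frac{|\nabla u|^p+F(u)}{u^p}(x_0)\le\frac C{R^p}
\left[\frac{u(x_0)}{\inf_{\B_R(x_0)}u}\right]^{\frac{p(p-1)}{m-p}}.
\end{equation}
The right-hand side is read as $+\infty$ if the infimum is zero.
\end{theorem}

\begin{remark}
With $b=u^{-(p-1)/(m-p)}$ the estimate gives $|\nabla b|(x_0)\le CR^{-1}\sup_{\B_R}b$. The exponent on the right of \eqref{est} cannot be lowered, as one sees by letting $R\to\infty$ for the functions \eqref{bubble} below.
\end{remark}

For the critical power we obtain the following inequalities. In the case of the Euclidean Laplacian they are due to Schoen ({\it see} \cite{LZ}).

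\begin{theorem} \label{thm-harnack}
Let $(M,g,d\mu)$ be a complete smooth metric measure space with $\Ric_f^m\ge0$ and let $1<p<m$. There is $C=C(m,p)$ such that every solution of $-\Delta_{p,f}u=u^{p^*-1}$ in $\B_{8R}$ satisfies
\[
\sup_{\B_R}u\,\Big(\inf_{\B_R}u\Big)^{p-1}\le\frac C{R^{m-p}},\qquad
\int_{\B_R}\big(|\nabla u|^p+u^{p^*}\big)\le C\,\frac{\mu(\B_R)}{R^m}.
\]
\end{theorem}

The main application concerns entire solutions, that is, solutions defined on all of $M$.

\begin{theorem} \label{thm-rigid}
Let $(M,g,d\mu)$ be a complete smooth metric measure space with $\Ric_f^m\ge0$. Let $1<p<m$ and assume \eqref{H}. If \eqref{eq} has an entire solution $u$, then $m=n$, $f$ is constant and $(M,g)$ is isometric to $\mathbb R^n$. Moreover
\begin{equation} \label{bubble}
u(x)=\big(A+B|x-x_*|^{p'}\big)^{-\frac{n-p}p}
\end{equation}
for some $A,B>0$ and $x_*\in\mathbb R^n$, and
\[
\N(t)=nA\Big(\frac{n-p}{p-1}B\Big)^{p-1}t^{p^*-1},\qquad 0<t\le\max u.
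\]
\end{theorem}

Taking $m=n$ and $\N(t)=t^{p^*-1}$ answers the question posed in the introduction.

\begin{corollary}
Let $(M,g)$ be a complete connected $n$-manifold with $\Ric\ge0$ and let $1<p<n$. Then $-\Delta_pu=u^{p^*-1}$ has a positive entire solution if and only if $M$ is isometric to $\mathbb R^n$. Every such solution has the form \eqref{bubble}.
\end{corollary}

\begin{remark}
The constant $p^*$ in \eqref{H} cannot be increased, since supercritical powers admit positive radial solutions on $\mathbb R^n$ ({\it see} \cite{SeZ}). For $p=2$ and $n\ge3$ the corollary shows that a complete Ricci-flat manifold other than $\mathbb R^n$ has no conformal metric, complete or not, of constant positive scalar curvature.
\end{remark}

\section{Differential inequalities: $\mathscr L=\dv(v^{2-m}\mathcal A\nabla\,\cdot\,)$ acting on $P$} \label{sec3}

From now on we assume $\Ric_f^m\ge0$ and \eqref{H}. Let $u$ be a solution in $\Omega$. Put $\ell=(m-p)/p$ and $a=m/p'$, so that $a+\ell=m-1$ and $\ell p^*=m$. Define
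\[
v=u^{-1/\ell},\qquad b=v^{1/p'},\qquad X=|\nabla v|^{p-2}\nabla v.
\]
With $u=v^{-\ell}$, the nonlinearity gives rise to three functions of $v$:
\[
\Sigma(v)=\ell^{1-p}v^{m-1}u\N(u),\qquad \Gamma(v)=m\ell^{-p}v^{m-1}F(u),\qquad \beta(v)=v\Gamma(v).
\]
Our auxiliary function is the positive continuous function
\begin{equation} \label{P}
P=a\frac{|\nabla v|^p}v+\Gamma(v)=m\ell^{-p}\,\frac{b^p}{u^p}\Big[\frac{|\nabla u|^p}{p'}+F(u)\Big].
\end{equation}
The second expression follows from $\nabla u=-\ell v^{-m/p}\nabla v$ and $b^p/u^p=v^{m-1}$. It also follows that
\begin{equation} \label{grad}
|\nabla b|^p\le CP,\qquad |\nabla u|^{p-1}\le CP^{1/p'}b^{1-m},\qquad C=C(m,p).
\end{equation}

\begin{lemma} \label{lem-v}
We have $(\sigma/p^*)\Gamma\le\Sigma\le\Gamma$ and $\beta'=m(\Gamma-\Sigma)\ge0$. The weak divergence $H=\dv X$ is the positive continuous function
\begin{equation} \label{eq-v}
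H=a\frac{|\nabla v|^p}v+\Sigma(v)=P-\frac{\beta'(v)}m.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Sigma/\Gamma=u\N(u)/(p^*F(u))$, the first assertion is \eqref{H}. The formula for $\beta'$ follows from $du/dv=-\ell u/v$. Finally $|\nabla u|^{p-2}\nabla u=-\ell^{p-1}v^{-a}X$, so \eqref{eq} reads $v^a\dv(v^{-a}X)=\Sigma(v)$. This is \eqref{eq-v}.
\end{proof}

On $\mathscr R$ we introduce the positive definite tensor $\mathcal A$ and the linear operator $\mathscr L$ by
\[
\mathcal A=|\nabla v|^{p-2}\Big[I+(p-2)\frac{\nabla v\otimes\nabla v}{|\nabla v|^2}\Big],\qquad
\mathscr L[w]=\dv(v^{2-m}\mathcal A\nabla w).
\]
We shall also use the perturbation obtained by adding a constant to $F$. For $\varepsilon\ge0$ let $P_\varepsilon=P+\varepsilon v^{m-1}$ and $\beta_\varepsilon(v)=\beta(v)+\varepsilon v^m$. Then
\begin{equation} \label{eps}
vP_\varepsilon=a|\nabla v|^p+\beta_\varepsilon(v),\qquad H=P_\varepsilon-\beta_\varepsilon'(v)/m.
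\end{equation}

\begin{lemma} \label{lem-bochner}
For every $\varepsilon\ge0$ we have $P_\varepsilon\in W^{1,2}_{loc}(\mathscr R)$ and, weakly in $\mathscr R$,
\begin{equation} \label{LP}
\mathscr L[P_\varepsilon]\ge\frac{(p-1)(m-1)}m\,v^{1-m}H\beta_\varepsilon'(v)\ge0.
\end{equation}
\end{lemma}

\begin{proof}
On $\mathscr R$ both $X$ and $P_\varepsilon$ are continuous and of class $W^{1,2}_{loc}$. Let $J$ be the endomorphism $\xi\mapsto\nabla_\xi X$, so that $J=\mathcal A\nabla\nabla v$. Differentiating the first identity in \eqref{eps} gives
\[
v\nabla P_\varepsilon=m(p-1)(\nabla\nabla v)X-(P_\varepsilon-\beta'_\varepsilon)\nabla v.
\]
Apply $\mathcal A$, and use $\mathcal A\nabla v=(p-1)X$ and $\beta'_\varepsilon=m(P_\varepsilon-H)$. We obtain
\begin{equation} \label{Y}
Y:=\frac{v\,\mathcal A\nabla P_\varepsilon}{m(p-1)}=JX-HX+\frac{m-1}mP_\varepsilon X,\qquad
\langle Y,\nabla v\rangle=\frac vm\langle\nabla P_\varepsilon,X\rangle.
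\end{equation}

The weighted Bochner formula for a vector field $X$, with $J=\nabla X$ and $H=\dv X$, is
\[
\dv(JX-HX)={\rm tr}(J^2)-H^2+\Ric_f(X,X).
\]
It extends by approximation, in the sense of distributions, from smooth fields to fields in $W^{1,2}_{loc}$. We combine it with \eqref{Y}. The terms containing $\langle\nabla P_\varepsilon,X\rangle$ cancel, leaving
\begin{equation} \label{divY}
v^{m-1}\dv(v^{1-m}Y)={\rm tr}(J^2)+\Ric_f(X,X)-H^2+\frac{m-1}mP_\varepsilon H.
\end{equation}

Now $J$ is similar to the symmetric endomorphism $\mathcal A^{1/2}(\nabla\nabla v)\mathcal A^{1/2}$, so ${\rm tr}(J^2)\ge({\rm tr}J)^2/n$. Since ${\rm tr}J=H+\langle\nabla f,X\rangle$ and $\Ric_f^m\ge0$,
\[
{\rm tr}(J^2)+\Ric_f(X,X)\ge\frac{(H+\langle\nabla f,X\rangle)^2}n+\frac{\langle\nabla f,X\rangle^2}{m-n}\ge\frac{H^2}m.
\]
The terms in $f$ are absent when $m=n$. Hence the right-hand side of \eqref{divY} is at least
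\[
\frac{m-1}mH(P_\varepsilon-H)=\frac{m-1}{m^2}H\beta'_\varepsilon.
\]
Multiplying by $m(p-1)v^{1-m}$ gives \eqref{LP}.
\end{proof}

Although \eqref{LP} is only asserted away from the critical points of $u$, the maximum principle holds across them.

\begin{lemma} \label{lem-max}
If $D$ is a non-empty open set with compact closure in $\Omega$, then
\[
\max_{\overline D}P=\max_{\partial D}P.
\]
Consequently, if $\overline{\B_r(y)}\subset\Omega$ and $k<P(y)$, there is a path from $y$ to $\partial\B_r(y)$, contained in $\overline{\B_r(y)}$, along which $P>k$.
\end{lemma}

\begin{proof}
The boundary $\partial D$ is non-empty. Otherwise $D=M$ would be compact, and testing \eqref{eq} with $1$ would contradict $\N>0$. So it suffices to show that $P_\varepsilon$ has no local maximum when $\varepsilon>0$, and then let $\varepsilon\to0$.

Suppose that $y$ is a local maximum point. If $y\in\mathscr R$, the strong maximum principle \cite[Theorem 8.19]{GT} makes $P_\varepsilon$ constant near $y$. This contradicts \eqref{LP}, as $H\beta'_\varepsilon>0$.

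Thus $\nabla v(y)=0$. Write $v_0=v(y)$, $k_0=P_\varepsilon(y)=\beta_\varepsilon(v_0)/v_0$ and $\gamma_0=k_0-\beta_\varepsilon'(v_0)$. By \eqref{eps}, as $x\to y$,
\begin{equation} \label{crit}
a|\nabla v|^p\le k_0v-\beta_\varepsilon(v)=(\gamma_0+o(1))(v-v_0).
\end{equation}
Also $H(y)=k_0-\beta'_\varepsilon(v_0)/m>\gamma_0$.

If $\gamma_0<0$, then \eqref{crit} forces $v\le v_0$ near $y$, so $u$ has a local minimum at $y$. By the strong minimum principle for supersolutions \cite{Tr}, $u$ is constant near $y$. This contradicts $\N>0$.

If $\gamma_0\ge0$, choose $\gamma$ with $\gamma_0<\gamma<H(y)$. Near $y$ we have $a|\nabla v|^p\le\gamma|v-v_0|$, so $|v-v_0|^{1/p'}$ is Lipschitz with constant $(\gamma/a)^{1/p}/p'$. Therefore
\[
|X|\le(\gamma/a)^{1/p'}|v-v_0|^{1/p'}\le\frac\gamma m\,d(\cdot,y).
\]
Apply the divergence theorem on $\B_r(y)$, divide by $\mu(\B_r(y))$ and let $r\to0$. This gives $H(y)\le\gamma n/m\le\gamma$, again a contradiction.

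For the last assertion let $D$ be the component of $\{P>k\}$ containing $y$. If $D\subset\B_r(y)$, then $P=k$ on $\partial D$, contrary to what was just proved. So $D$ contains a path from $y$ that leaves $\B_r(y)$, and we stop this path at its first exit.
\end{proof}

\section{Localisation in geodesic balls $\B_R$ and proof of Theorem \ref{thm-local}} \label{sec4}

We first collect the standard consequences of $\Ric_f^m\ge0$ that we need. For $(i)$ see \cite{Qi} and for $(ii)$ see \cite{Ra}. Together they give the local Sobolev inequalities of dimension $m$ \cite{HK}. Part $(iii)$ is the resulting weak Harnack inequality of Moser and Trudinger; see \cite{Tr}, and \cite{SC,BB} for manifolds and metric measure spaces.

\begin{lemma} \label{lem-standard}
On a complete smooth metric measure space with $\Ric_f^m\ge0$ the following hold.
\begin{itemize}
\item[$(i)$] For every $x$ the ratio $\mu(\B_r(x))/r^m$ is non-increasing in $r$. The function $d=d(\cdot,x)$ satisfies $\Delta_fd\le(m-1)/d$ weakly on $M\setminus\{x\}$, where $\Delta_f=\dv\nabla$.
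\item[$(ii)$] If $w\in W^{1,1}(\B_{2r})$ and $\bar w=\fint_{\B_r}w$, then
$\fint_{\B_r}|w-\bar w|\le C(m)\,r\fint_{\B_{2r}}|\nabla w|$.
\item[$(iii)$] Let $q>1$ and let $\mathsf A$ be a measurable symmetric tensor with eigenvalues in $[\Lambda^{-1},\Lambda]$. Suppose that $w\ge0$ is continuous, lies in $W^{1,q}_{loc}(\B_{2r})$ and satisfies $\dv(|\nabla w|^{q-2}\mathsf A\nabla w)\le0$ weakly. If $\tau>0$ and $\tau(m-q)<m(q-1)$, then
\[
\Big(\fint_{\B_r}w^\tau\Big)^{1/\tau}\le C(m,q,\tau,\Lambda)\inf_{\B_r}w.
\]
\end{itemize}
\end{lemma}

In the rest of this section $c$ and $C$ denote positive constants depending only on $m$, $p$ and $\sigma$. The next lemma shows that the desired estimate holds on average.

\begin{lemma} \label{lem-avg}
If $u$ is a solution in $\B_{2r}$ and $0<s<m$, then
\begin{equation} \label{avg}
\fint_{\B_r}\frac P{b^p}\le\frac C{r^p},\qquad
\fint_{\B_r}b^{-s}\le C(m,p,s)\Big(\sup_{\B_r}b\Big)^{-s}.
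\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be a cut-off function supported in $\B_{2r}$, with $\phi=1$ on $\B_r$ and $|\nabla\phi|\le2/r$. Testing \eqref{eq} with $u^{1-p}\phi^p$ and using Young's inequality gives
\[
\int\frac{u\N(u)+|\nabla u|^p}{u^p}\,\phi^p\le C\int|\nabla\phi|^p.
\]
The first bound follows from \eqref{H}, \eqref{P} and volume comparison. The second is Lemma \ref{lem-standard}$(iii)$ with $w=u$, $q=p$ and $\tau=s(p-1)/(m-p)$.
\end{proof}

We now pass from averages to points at which $P$ is almost maximal.

\begin{proposition} \label{prop-key}
There are $c_0,\eta\in(0,1)$, depending only on $m$, $p$ and $\sigma$, with the following property. Let $u$ be a solution in $\B_{8r}(y)$. If $P\le K$ in this ball and $P(y)>(1-\eta)K$, then
\[
\sup_{\B_{4r}(y)}b>c_0K^{1/p}r.
\]
\end{proposition}

\begin{proof}
The constant $c_0$ is fixed in Step 1, and $\eta$ at the end of Step 5. Suppose that the conclusion fails. It holds for small radii, both of its sides are continuous in $r$, and the hypotheses pass to smaller balls. After decreasing $r$ we may therefore assume equality.

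Replacing $g$ by $\lambda^2g$ and $u$ by $\kappa u$ replaces $\N(t)$ by $\lambda^{-p}\kappa^{p-1}\N(t/\kappa)$, and so preserves \eqref{H}. It multiplies $P/b^p$ by $\lambda^{-p}$ and $b$ by $\kappa^{-(p-1)/(m-p)}$. Hence we may take $r=K=1$. Adding a constant to $f$, we arrive at
\begin{equation} \label{norm}
P\le1\ \text{in }\B_8,\qquad P(y)>1-\eta,\qquad \sup_{\B_4}b=c_0,\qquad \mu(\B_1)=1,
\end{equation}
with all these balls centred at $y$. In particular $v\le1$ in $\B_4$. By volume comparison, $\mu(\B_8)\le C$, and $\mu(\B_t(x))\ge ct^m$ for $x\in\B_1$ and $t\le1$.

\medskip\noindent
{\bf Step 1. The function $P$ is small on half of $\B_1$.} By \eqref{avg} we have $\int_{\B_1}P\le Cc_0^p$. Fix $c_0\in(0,1)$ so that the right-hand side is at most $1/4$. Then
\begin{equation} \label{half}
\mu(\B_1\cap\{P\le1/2\})\ge1/2.
\end{equation}

\medskip\noindent
{\bf Step 2. The measure of the degenerate set.} Put $G=v-\beta(v)$. By \eqref{P},
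\begin{equation} \label{G}
a|\nabla v|^p=G-v(1-P)\le G\le v.
\end{equation}
In particular $G\ge0$, and we define $\rho=G^{1/p'}$. Since $0\le\beta'(v)\le m\Gamma(v)\le m$, inequality \eqref{G} bounds $|\nabla\rho|$ wherever $\rho>0$. So $\rho$ is locally Lipschitz, with $|\nabla\rho|\le L$ for some $L=L(m,p)\ge1$. We claim that
\begin{equation} \label{vol}
\mu(\B_3\cap\{\rho\le t\})\le Ct^{m-1/2},\qquad t>0.
\end{equation}

Let $s=m-1/2>1$ and $\rho_\delta=(G+\delta)^{1/p'}$ with $\delta>0$. Let $\phi$ be a cut-off function supported in $\B_4$, with $\phi=1$ on $\B_3$ and $|\nabla\phi|\le2$. Testing $\dv X=H$ with $(\phi/\rho_\delta)^s$ gives
\[
\int H\Big(\frac\phi{\rho_\delta}\Big)^s
=\frac s{p'}\int(1-\beta')\frac{|\nabla v|^p}{G+\delta}\Big(\frac\phi{\rho_\delta}\Big)^s
-s\int\Big(\frac\phi{\rho_\delta}\Big)^{s-1}\frac{\langle X,\nabla\phi\rangle}{\rho_\delta}.
\]
By \eqref{G} we have $|\nabla v|^p/(G+\delta)\le p'/m$ and $|X|\le C\rho_\delta$. Hence
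\begin{equation} \label{test}
\int E\Big(\frac\phi{\rho_\delta}\Big)^s\le C\int\Big(\frac\phi{\rho_\delta}\Big)^{s-1},\qquad
E=H-\frac sm(1-\beta')_+.
\end{equation}
Recall from Lemma \ref{lem-v} that $H\ge\Sigma=\Gamma-\beta'/m$ and $\Sigma\ge\sigma\Gamma/p^*$. There are three cases.
\begin{itemize}
\item Where $\Gamma\ge1-1/(4m)$ and $\beta'\le1$, we have
$E\ge\Gamma-s/m+(s-1)\beta'/m\ge1/(4m)$.
\item Where $\Gamma\ge1-1/(4m)$ and $\beta'>1$, we have $E=H\ge\sigma/(2p^*)$.
\item Where $\Gamma<1-1/(4m)$, we have $E\ge-1$ and $G=v(1-\Gamma)\ge v/(4m)$, so $\rho_\delta\ge cb$.
\end{itemize}
It follows from \eqref{test} that
\[
\int\Big(\frac\phi{\rho_\delta}\Big)^s\le C\int_{\B_4}b^{-s}+C\int\Big(\frac\phi{\rho_\delta}\Big)^{s-1}.
\]
The first term on the right is bounded, by \eqref{avg} and \eqref{norm}. The second is absorbed by Young's inequality. Letting $\delta\to0$ gives $\int_{\B_3}\rho^{-s}\le C$, and \eqref{vol} follows.

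\medskip\noindent
{\bf Step 3. An almost maximal point outside the degenerate set.} Lemma \ref{lem-max} provides a path in $\overline{\B_{1/2}}$ from $y$ to $\partial\B_{1/2}$ along which $P>1-\eta$. Suppose that $\rho\le t\le1/8$ on the whole path. For each integer $0\le j\le1/(4t)$ choose a point of the path at distance $2jt$ from $y$. The balls of radius $t$ about these points are disjoint, and $\rho\le(1+L)t$ on each of them. By \eqref{vol},
\[
ct^{m-1}\le Ct^{m-1/2}.
\]
This is false for a suitably small $t=t_0(m,p,\sigma)\le1/8$. Hence there is a point $z$ with
\begin{equation} \label{z}
z\in\overline{\B_{1/2}},\qquad P(z)>1-\eta,\qquad \rho(z)>t_0.
\end{equation}
Set $r_0=t_0/(4L)$. Then $\B_{2r_0}(z)\subset\B_1$, and $\rho>t_0/2$ on this ball. Neither $t_0$ nor $r_0$ depends on $\eta$.

\medskip\noindent
{\bf Step 4. A uniformly elliptic inequality.} Let $0<t\le t_0/4$, to be chosen below. Constants $C_t$ may depend on $t$ as well, but not on $\eta$. Put
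\[
\theta=\tfrac12(t/2)^{p'},\qquad D=\B_4\cap\{\rho>t/2\},\qquad W=\min(1-P,\theta)\ge0.
\]
On $D\cap\{P\ge1-\theta\}$, relation \eqref{G} gives
\[
\theta\le a|\nabla v|^p\le1,\qquad 2\theta\le v\le1.
\]
Define $\mathsf A=v^{2-m}\mathcal A$ on this set and $\mathsf A=I$ on the rest of $D$. Its eigenvalues lie in $[C_t^{-1},C_t]$.

We have $W\in W^{1,2}_{loc}(D)$ and $\dv(\mathsf A\nabla W)\le0$ in $D$. Indeed, in $D\cap\mathscr R$ the function $W$ is the minimum of an $\mathscr L$-supersolution and a constant, and $\mathsf A\nabla W=v^{2-m}\mathcal A\nabla W$ almost everywhere. Near any point of $D\setminus\mathscr R$ we have $P<1-\theta$, so $W$ is constant there.

Since $W(z)<\eta$, Lemma \ref{lem-standard}$(iii)$ with $q=2$ and $\tau=1$ gives $\fint_{\B_{r_0}(z)}W\le C_t\eta$. Thus, once $\eta$ is small in terms of $t$,
\begin{equation} \label{good}
\mu\big(\B_{r_0}(z)\cap\{W\le\sqrt\eta\}\big)\ge\tfrac12\mu(\B_{r_0}(z))\ge c_1,
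\end{equation}
where $c_1\in(0,1/2)$ depends only on $m$, $p$ and $\sigma$.

Next let $\psi$ be the product of $\min\{1,(4\rho/t-3)_+\}$ and a cut-off function supported in $\B_3$ and equal to $1$ on $\B_2$. Then $\psi$ has compact support in $D$ and $|\nabla\psi|\le C/t$. Testing the inequality for $W$ with $\psi^2/(W+\eta)$ yields
\begin{equation} \label{log}
\int_{\B_2\cap\{\rho\ge t\}}|\nabla\log(W+\eta)|^2\le C_t\int|\nabla\psi|^2\le C_t.
\end{equation}

\medskip\noindent
{\bf Step 5. Conclusion.} Assume also that $\sqrt\eta<\theta$, and define
\[
\chi=\frac{\log\big(\theta/\max(W,\sqrt\eta)\big)}{\log(\theta/\sqrt\eta)},\qquad
\zeta=\min\{1,(\rho/t-1)_+\},\qquad w=\chi\zeta.
\]
Both factors take values in $[0,1]$, and $w\in W^{1,2}(\B_2)$. On the set in \eqref{half} we have $W=\theta$, so $w=0$. On the set in \eqref{good} we have $\rho\ge2t$, so $w=1$. Therefore $\int_{\B_1}|w-\bar w|\ge c_1$.

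On the other hand $|\nabla\chi|\le2|\nabla\log(W+\eta)|/\log(\theta/\sqrt\eta)$ in $D$. The Poincar\'e inequality, \eqref{log} and \eqref{vol} now give
\begin{align*}
c_1\le C\int_{\B_2}|\nabla w|
&\le\frac{C_t}{\log(\theta/\sqrt\eta)}+\frac Ct\,\mu(\B_2\cap\{\rho\le2t\})\\
&\le\frac{C_t}{\log(\theta/\sqrt\eta)}+Ct^{m-3/2}.
\end{align*}
As $m\ge2$, we can fix $t$ so that the last term is less than $c_1/2$. We then fix $\eta$ so small that the earlier requirements hold and the first term is also less than $c_1/2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
We use the familiar point selection argument ({\it cf.} \cite{PQS}). Let $y$ maximise $(R/2-d(x,x_0))^pP(x)$ over $\overline{\B_{R/2}(x_0)}$, and put $\delta=R/2-d(y,x_0)>0$. Fix $\kappa=\kappa(m,p,\sigma)\in(0,1)$ with $(1-\kappa)^p>1-\eta$. By maximality,
\[
P\le K:=(1-\kappa)^{-p}P(y)\qquad\text{in }\B_{\kappa\delta}(y).
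\]
Proposition \ref{prop-key} with $8r=\kappa\delta$ gives $\delta^pP(y)\le C\sup_{\B_R(x_0)}b^p$. Since $(R/2)^pP(x_0)\le\delta^pP(y)$, we conclude that
\begin{equation} \label{Pest}
P(x_0)\le\frac C{R^p}\sup_{\B_R(x_0)}b^p.
\end{equation}
By \eqref{P} and $b=u^{-(p-1)/(m-p)}$ this is \eqref{est}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-harnack}]
Here $\sigma=p^*$ and $\Gamma(v)=\ell^{1-p}/v$. Let $S=\sup_{\B_{4R}}b$. By \eqref{Pest} we have $P\le C(S/R)^p$ in $\B_{3R}$. Since $\Gamma\le P$,
\begin{equation} \label{supu}
\sup_{\B_{3R}}u\le C(S/R)^{m-p}.
\end{equation}
From \eqref{avg} and volume comparison,
\[
\Big(\sup_{\B_R}b\Big)^{1-m}\le C\fint_{\B_{4R}}b^{1-m}\le CS^{1-m}.
\]
Hence $(\inf_{\B_R}u)^{p-1}=(\sup_{\B_R}b)^{p-m}\le CS^{p-m}$. Together with \eqref{supu} this proves the first inequality.

The same average bound and \eqref{grad} give
\[
I:=\frac1R\int_{\B_{3R}}|\nabla u|^{p-1}\le C\mu(\B_R)R^{-p}S^{p-m}.
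\]
Testing the equation with a cut-off function gives $\int_{\B_{2R}}u^{p^*-1}\le CI$. Testing it with $u$ times a cut-off function supported in $\B_{2R}$ then gives
\[
\int_{\B_R}\big(|\nabla u|^p+u^{p^*}\big)\le CI\sup_{\B_{3R}}u.
\]
The second inequality follows from \eqref{supu}.
\end{proof}

\section{Entire solutions to $-\Delta_{p,f}u=\N(u)$: Proof of Theorem \ref{thm-rigid}} \label{sec5}

Let $u$ be an entire solution. Since $\N>0$, the manifold is not compact. Fix $x_0\in M$ and write $d=d(\cdot,x_0)$ and $\B_R=\B_R(x_0)$. In this section constants may depend on $u$ and on the space.

\medskip\noindent
{\bf Step 1. Boundedness of $P$ and finiteness of the mass.} Let $\nu=(m-p)/(p-1)$. As $(\nu+1)(p-1)=m-1$, Lemma \ref{lem-standard}$(i)$ gives
\[
\Delta_{p,f}\,d^{-\nu}=-\nu^{p-1}\dv(d^{1-m}\nabla d)\ge0\qquad\text{on }M\setminus\{x_0\}.
\]
Compare $u$ with $(\min_{\overline{\B_1}}u)(d^{-\nu}-R^{-\nu})$ on $\B_R\setminus\overline{\B_1}$ and let $R\to\infty$. This gives $u\ge cd^{-\nu}$ for $d\ge1$, and therefore $b\le C(1+d)$ on $M$.

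Applying \eqref{Pest} at an arbitrary centre and letting $R\to\infty$, we find that $P$ is bounded on $M$. By \eqref{grad}, $b$ is Lipschitz. Since $P(x_0)>0$, estimate \eqref{Pest} also gives $\sup_{\B_R}b\ge cR$ for all $R$. Thus by \eqref{avg},
\begin{equation} \label{decay}
\fint_{\B_R}b^{1-m}\le CR^{1-m}.
\end{equation}
Testing \eqref{eq} with a cut-off function and using \eqref{grad}, we obtain
\[
\int_{\B_R}\N(u)\le\frac CR\int_{\B_{2R}}b^{1-m}\le C\,\frac{\mu(\B_{2R})}{(2R)^m}.
\]
The right-hand side is non-increasing in $R$, while the left-hand side is positive and non-decreasing. So the total mass is finite and $\lim_{R\to\infty}\mu(\B_R)/R^m>0$. This limit does not depend on the centre. Volume comparison therefore yields
\begin{equation} \label{mass}
\int_M\N(u)<\infty,\qquad \mu(\B_r(x))\ge cr^m\quad\text{for all }x\in M,\ r>0.
\end{equation}

\medskip\noindent
{\bf Step 2. The functions $\Gamma(v)$ and $u$ vanish at infinity.} For $x\in M$ let $\B^x$ be the ball of radius $\kappa b(x)$ about $x$. Fix $\kappa>0$ so small that this radius is at most $(1+d(x))/2$ and $b(x)/2\le b\le2b(x)$ on $\B^x$.

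By \eqref{H}, the function $F$ is increasing and $F(t)/t^{p^*}$ is non-increasing. Hence $\N(u)\ge cF(u(x))/u(x)$ on $\B^x$. Since $v^{m-1}u=b^m$, the volume bound in \eqref{mass} gives
\[
\Gamma(v(x))=m\ell^{-p}\,b(x)^m\,\frac{F(u(x))}{u(x)}\le C\int_{\B^x}\N(u).
\]
The mass is finite and $\B^x$ leaves every compact set as $d(x)\to\infty$. So $\Gamma(v)\to0$ at infinity.

For each $T>0$ the function $\Gamma(v)$ equals a positive constant on $\{b=T\}$, so this level set is compact. Suppose that $b(x_j)<T$ along a sequence with $d_j=d(x_j)\to\infty$. For large $j$ the connected set $\B_{d_j/2}(x_j)$ misses $\{b=T\}$, so $b<T$ throughout it. By volume comparison, $\fint_{\B_{2d_j}}b^{1-m}\ge cT^{1-m}$, contradicting \eqref{decay}. Hence $b\to\infty$ and $u\to0$ at infinity.

\medskip\noindent
{\bf Step 3. The function $P$ attains its maximum.} The closed set $M\setminus\mathscr R$ is non-empty, because $u$ has a maximum. On it $P=\Gamma(v)$, so by Step 2 the number
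\[
K=\max_{M\setminus\mathscr R}P>0
\]
is well defined. We claim that $P\le K$ on $M$.

Let $k>K$ and $w=(P-k)_+$. This function is bounded and its support lies in $\mathscr R$, so $w\in W^{1,2}_{loc}(M)$. For $t>0$ the function $\psi_t=\min\{1,(u/t-1)_+\}$ has compact support. On $\mathscr R\cap\{t<u<2t\}$,
\[
v^{2-m}\langle\mathcal A\nabla\psi_t,\nabla\psi_t\rangle
=(p-1)\ell^2\frac{u^2}{t^2}v^{-m}|\nabla v|^p\le C|\nabla u|^p.
\]
Testing \eqref{LP} with $w\psi_t^2$, and then \eqref{eq} with $\psi_t$, gives
\[
\int_{\mathscr R}\psi_t^2\,v^{2-m}\langle\mathcal A\nabla w,\nabla w\rangle
\le C\int_{\{t<u<2t\}}|\nabla u|^p=Ct\int\N(u)\psi_t\le Ct.
\]
Letting $t\to0$ shows that $w$ is constant. It vanishes on $M\setminus\mathscr R$, so $w\equiv0$. The claim follows on letting $k\downarrow K$.

\medskip\noindent
{\bf Step 4. Rigidity.} Apply Lemma \ref{lem-max} on a large ball. By Step 2 we obtain a point $z$ with $P(z)=K$ and $\Gamma(v(z))<K$. Let $D$ be the component of $\{\Gamma(v)<K\}$ containing $z$.

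Every point of $D$ at which $P=K$ lies in $\mathscr R$. By the strong maximum principle these points form an open subset of $D$, and this subset is also closed in $D$. Hence $P\equiv K$ in $D$. Now \eqref{LP} and $H>0$ force $\beta'(v)=0$ in $D$. So $\beta(v)$ equals a constant $\beta_0>0$ there, and
\[
a|\nabla v|^p=Kv-\beta_0,\qquad \dv X=K\qquad\text{in }D.
\]
Define
\begin{equation} \label{V}
V=\frac mK\Big(\frac{Kv-\beta_0}a\Big)^{1/p'}\quad\text{in }D,\qquad V=0\quad\text{in }M\setminus D.
\end{equation}
Since $\Gamma(v)=K$ on $\partial D$, the function $V$ is continuous. In $D$ we compute
\[
|\nabla V|=1,\qquad X=\frac KmV\nabla V,\qquad \Delta_fV^2=2m.
\]
In particular $V$ is smooth in $D$ and $1$-Lipschitz on $M$.

Follow the integral curve of $-\nabla V$ from $z$. It has unit speed, and $V$ decreases along it at unit rate. By completeness it converges, at time $V(z)$, to a point $x_*\in\partial D$. Write $d_*=d(\cdot,x_*)$. Then $d_*(z)\le V(z)$, whereas $V\le d_*$ on $M$ by the Lipschitz bound.

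By Lemma \ref{lem-standard}$(i)$ we have $\Delta_f(V^2-d_*^2)\ge0$ weakly in $D$. The function $V^2-d_*^2$ attains its maximum value zero at $z$, so $V=d_*$ in $D$. Consequently $\partial D=\{x_*\}$. As $M\setminus\{x_*\}$ is connected, it equals $D$.

Thus $d_*^2$ is smooth on $M$ and $\Delta_fd_*^2=2m$. Evaluating at $x_*$ gives $m=n$, so $f$ is constant and $\Ric\ge0$. Integrating $\Delta d_*^2=2n$ over balls shows that ${\rm vol}(\B_r(x_*))/r^n$ is constant. By the equality case of the Bishop-Gromov theorem, $(M,g)$ is isometric to $\mathbb R^n$.

Finally, \eqref{V} with $V=|x-x_*|$ gives $v=A+B|x-x_*|^{p'}$, where $K=n(p'B)^{p-1}$ and $\beta_0=KA$. This is \eqref{bubble}. Since $\Sigma=\Gamma=\beta_0/v$ on the range of $v$,
\[
\N(u)=\ell^{p-1}\beta_0\,u^{p^*-1}=nA\Big(\frac{n-p}{p-1}B\Big)^{p-1}u^{p^*-1}.
\]
The range of $u$ is $(0,\max u]$, and the theorem is proved. \hfill$\square$

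\end{document}
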